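\documentclass[11pt,letterpaper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\dout}{\partial^{\mathrm{out}}}

\begin{document}

\title{Incoherence of free extensions of free groups and surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every extension of a finitely generated nonabelian free group, or of a closed hyperbolic surface group, by a nonabelian free group is incoherent. This settles a problem of Wise and of Kropholler--Walsh, and a question of Hillman on surface bundles over surfaces. The main step concerns high powers: independent pseudo-Anosov classes, and independent atoroidal fully irreducible outer automorphisms, have powers which generate a free group whose extension is virtually special. We use flaring and attraction to build a quasiconvex wall in this extension.
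\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\Pi$ be a free group of finite rank $\geq 2$, or the fundamental group of a closed surface of negative Euler characteristic, and consider an extension
\[1\to \Pi\to H\to Q\to 1.\]
A group is \emph{coherent} if all of its finitely generated subgroups are finitely presented. When $Q$ is cyclic, $H$ is coherent, by Scott \cite{Sco73} for surfaces and by Feighn--Handel \cite{FH99} for free groups. On the other hand, $F_2\times F_2$ is incoherent. When $Q$ is nonabelian free, $H$ need not contain $F_2\times F_2$, and it is often hyperbolic. We study two questions about these groups.

\begin{question}[Wise \cite{Wis20}, Kropholler--Walsh \cite{KW22}, Hillman \cite{Hil15}]
Is $H$ incoherent whenever $Q$ is a nonabelian free group? Is the fundamental group of a surface bundle over a surface, with base and fiber of genus $\geq 2$, always incoherent?
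\end{question}

\begin{question}[see \cite{Mj24}]
If $Q$ is free and $H$ is hyperbolic, is $H$ virtually special?
\end{question}

We answer Question 1 in full.

\begin{theorem}\label{main1}
Let $1\to\Pi\to H\to Q\to 1$ be as above, and suppose that $Q$ contains a nonabelian free group. Then $H$ has a finitely generated subgroup whose second rational homology is infinite dimensional. In particular, $H$ is incoherent.
\end{theorem}

Thus $F_m\rtimes F_n$ is incoherent for all $m,n\geq 2$ and all monodromies. The same holds for all surface bundle groups in Question 1, including the atoroidal ones of Kent--Leininger \cite{KL24}.

To prove incoherence we are free to replace the generators of $Q$ by high powers. After this replacement we can answer Question 2. Convex cocompactness is recalled in Section \ref{sec:cc}.

\begin{theorem}\label{main2}
Let $\phi_1,\ldots,\phi_k$ be a basis of a convex cocompact free subgroup of $\Out(\Pi)$. There exists $N$ such that, for all $n_1,\ldots,n_k\geq N$, the extension of $\Pi$ by $\langle\phi_1^{n_1},\ldots,\phi_k^{n_k}\rangle$ is virtually special.
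\end{theorem}

This applies to suitable powers of any independent pseudo-Anosov classes, and of any independent atoroidal fully irreducible outer automorphisms (Corollary \ref{linear}). We make no claim about Question 2 for small exponents.

\subsection{From flaring to attraction}
Our use of high powers and flaring follows that of Ghosh--G\"ultepe \cite{GG23}, which goes back to \cite{Mos97,BFH97}. They isolate the part of the fiber which is not attracted to the laminations, and cone it off. Under high powers, the rest is attracted into disjoint sets, one for each of the $2k$ automorphisms $\phi_i^{\pm1}$. A combination theorem then gives relative hyperbolicity.

We use high powers and flaring to build a wall. Start from a \emph{cut} $\ell$ of a fiber, which is a geodesic in $\mathbb H^2$ or the midpoint of an edge in a tree. Instead of coning off what is not attracted, we separate it from $\ell$ by cuts of a second fiber, $N$ steps away. The number of cuts needed is independent of $N$, while flaring makes the number of choices for each of them tend to infinity. This leaves enough room to make all the cuts disjoint in a finite cover. The cuts around a complementary region form a \emph{cluster}. Seen from $\ell$, all other cuts of its cluster are attracted to a subset of the boundary which depends only on the direction of the second fiber (Proposition \ref{attraction}).

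\subsection{From attraction to virtual specialness}
A wall is obtained by attaching to each cut one cluster in each of the $2k$ directions. The attracting sets are disjoint, so a local-to-global argument shows that the wall is quasiconvex. A single such wall suffices, by theorems of Wise and Groves--Manning.

\subsection{From virtual specialness to incoherence}
A virtually special extension virtually maps to $\Z$ in a way that is nontrivial on the fiber. This is known to imply incoherence \cite{KW22}; see also \cite{FV21}. The classification of subgroups of $\Out(\Pi)$ reduces the existence of such a map, for arbitrary monodromy, to Theorem \ref{main2}.

\subsection{History and motivation}
Kropholler--Walsh \cite{KW22} proved incoherence when the fiber contributes to the first rational homology of the extension, and deduced it when the fiber is $F_2$. A solution of Question 1 was announced in the preprint \cite{KVW20}. As far as we know that argument was not completed, and the problem is treated as open in later work such as \cite{Koc}. We do not use \cite{KVW20}.

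For cyclic $Q$, Question 2 has a positive answer by Agol's theorem \cite{Ago13} and the cubulations of Dufour \cite{Duf12} and Hagen--Wise \cite{HW15,HW16}. Their walls descend from the cut-and-cross-join surfaces of Cooper--Long--Reid \cite{CLR94}, and so do ours. The use of finite covers to make the cuts disjoint appears in work of Masters \cite{Mas06}. For $Q$ of higher rank, the closest result is that of Mj \cite{Mj24}. He cubulates surface-by-free groups which admit a tight tree of curves with large subsurface projections. Theorem \ref{main2} needs no hypothesis on projections, and it also covers free fibers. The idea that one quasiconvex wall is enough is taken from the appendix to \cite{Mj24} by Manning, Mj and Sageev.

\subsection{Plan of the paper}
Section \ref{prelim} lists the results we quote. Section \ref{single} deals with one automorphism at a time: we construct clusters and prove attraction. In Section \ref{special} we assemble the wall and prove Theorem \ref{main2}. Theorem \ref{main1} is proved in Section \ref{incoherence}.

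\section{Preliminaries}\label{prelim}

\subsection{Convex cocompact subgroups}\label{sec:cc}
For $Q<\Out(\Pi)$, let $E_Q$ be the preimage of $Q$ in $\mathrm{Aut}(\Pi)$. It is an extension of $\Pi$ by $Q$. If $\Pi$ is the group of a closed orientable surface, \emph{convex cocompact} has the meaning of \cite{FM02}. If $\Pi$ is free of rank $\geq3$, we call a finitely generated $Q$ \emph{convex cocompact} if its infinite order elements are atoroidal and its orbit map to the free factor graph is a quasi-isometric embedding. We use the term only for these two kinds of $\Pi$. Elements are \emph{independent} if no two of them have a common nontrivial power.

\begin{theorem}\label{cc}
Let $Q<\Out(\Pi)$ be free and convex cocompact.
\begin{enumerate}
\item $E_Q$ is hyperbolic \cite{FM02,DT18}.
\item Every finitely generated subgroup of infinite index in $\Pi$ is quasiconvex in $E_Q$ \cite{DKL14,DT17,MR18}.
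\item The inclusion $\Pi\to E_Q$ extends to a continuous map $q\colon \Pi\cup\partial\Pi\to E_Q\cup\partial E_Q$ \cite{Mit98}.
\end{enumerate}
Moreover, finitely many independent pseudo-Anosov classes, or independent atoroidal fully irreducible outer automorphisms, have powers which form a basis of a convex cocompact free group \cite{FM02,BFH97,DT18}.
\end{theorem}

Finitely generated subgroups of a free group are undistorted. So those of a convex cocompact free group are again convex cocompact. We also use that finitely generated subgroups of $\Pi$ are quasiconvex in $\Pi$ and separable \cite{Hal49,Sco78}.

\subsection{Walls and virtually special groups}
A subgroup $L$ of a finitely generated group $G$ has \emph{codimension one} if there is an $L$-invariant function $u\colon G\to\Z/2$ with two properties. First, $u$ changes value along only finitely many $L$-orbits of edges of a Cayley graph. Second, neither level set of $u$ lies in a bounded neighborhood of $L$.

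\begin{theorem}\label{cubes}
Let $G$ be a hyperbolic group.
\begin{enumerate}
\item If $L<G$ is quasiconvex and has codimension one, then $G$ acts cocompactly and with unbounded orbits on a CAT(0) cube complex with quasiconvex hyperplane stabilizers \cite{Sag95,Sag97}.
\item For such an action all cell stabilizers are quasiconvex. If they are all virtually special, then so is $G$ \cite[Theorems A and D]{GM23}.
\item If $G$ is the fundamental group of a finite graph of finitely generated free groups, with edge groups quasiconvex in $G$, then $G$ is virtually special \cite{Wis21}.
\item If $G$ is virtually special, then $G$ is linear over $\Z$, and every quasiconvex subgroup has a finite index subgroup which is a retract of a finite index subgroup of $G$ \cite{HagW08}.
\end{enumerate}
\end{theorem}

\subsection{Chains in hyperbolic spaces}

\begin{lemma}[Chain lemma]\label{chain}
For every $\delta$ there exists $c_\delta>0$ with the following property. Let $P_0,\ldots,P_n$ be nonempty closed subsets of a proper geodesic $\delta$-hyperbolic space, and let $B\geq0$. Suppose that $d(P_i,P_{i+1})\geq 10B+c_\delta$ for all $i$, and that every geodesic from $P_{i-1}$ to $P_{i+1}$ passes within $B$ of $P_i$. Then for all $x_0\in P_0$ and $x_n\in P_n$ there are $x_i\in P_i$ such that
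\[d(x_0,x_n)\geq \tfrac12\sum_i d(x_i,x_{i+1}),\]
and $[x_0,x_n]$ lies in a neighborhood of $\bigcup_i[x_i,x_{i+1}]$ whose radius depends only on $B$ and $\delta$.
\end{lemma}

\begin{proof}
Choose the intermediate points to minimize $\sum d(x_i,x_{i+1})$. Comparing $x_i$ with a point of $P_i$ within $B$ of $[x_{i-1},x_{i+1}]$ shows that the Gromov product $(x_{i-1}\cdot x_{i+1})_{x_i}$ is at most $B$. Both conclusions now follow from the local-to-global principle for broken geodesics \cite[\S7.2]{Gro87}.
\end{proof}

\subsection{Overlaps}\label{sec:overlap}
Let $Y$ be a tree or $\mathbb H^2$, and let $P\subset Y$ be closed and convex. \emph{Projection} always means nearest point projection. For $x,x'\in (Y\cup\partial Y)\smallsetminus\partial P$, the \emph{overlap} $\langle x,x'\rangle_P$ is the distance from $P$ to the geodesic joining $x$ and $x'$. We set it to be $\infty$ if $x=x'\in\partial Y$. The following standard facts hold for a universal constant $c$.
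\begin{enumerate}
\item[(H1)] $\langle x,x''\rangle_P\geq\min\{\langle x,x'\rangle_P,\langle x',x''\rangle_P\}-c$.
\item[(H2)] A geodesic from $x$ to a point of $P\cup\partial P$ passes within $c$ of the projection of $x$ to $P$. If the projections of $x$ and $x'$ are at least $c$ apart, then the geodesic from $x$ to $x'$ passes within $c$ of both projections.
\end{enumerate}

\section{Cuts, flaring and attraction for a single automorphism}\label{single}

\subsection{Standing assumptions, notations and definitions}\label{sec:assump}
In Sections \ref{single} and \ref{special}, $Q$ is a convex cocompact free group with basis $\phi_1,\ldots,\phi_k$. We write $E=E_Q$ and fix lifts $t_i\in E$ of the $\phi_i$. A \emph{direction} is an element of $\{t_1^{\pm1},\ldots,t_k^{\pm1}\}$.

\smallskip
\noindent{\bf Cuts.} If $\Pi$ is free, let $Y$ be a Cayley tree, and call the midpoints of its edges \emph{cuts}. If $\Pi$ is a surface group, fix a hyperbolic structure and a finite filling collection of primitive closed geodesics. Let $Y=\mathbb H^2$, and call the lifts of these geodesics \emph{cuts}. In both cases fix a point $o\in Y$ which lies on no cut.

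The stabilizer $Z_\ell<\Pi$ of a cut $\ell$ is trivial or infinite cyclic. The two open half-spaces of $\ell$ give a partition
\[\partial\Pi\smallsetminus\partial Z_\ell=\partial^+\ell\sqcup\partial^-\ell\]
into nonempty open $Z_\ell$-invariant sets. We refer to the \emph{sign} of an ideal point for $\ell$.

\smallskip
\noindent{\bf Fibers.} The space $E\times_\Pi Y$ is a disjoint union of \emph{fibers} $gY$, indexed by $Q$. Translates of cuts by $E$ are also called cuts. Let $X$ be obtained by joining $go$ to $gt_io$ by a unit edge, for all $g\in E$ and all $i$. Then $E$ acts geometrically on $X$, so $X$ is hyperbolic. There is a $1$-Lipschitz map from $X$ to the Cayley tree of $Q$ which collapses each fiber to a vertex.

We write $d$ for the metric of a fiber and $d_X$ for that of $X$. Fibers are uniformly properly embedded: $d_X\leq d$, and a bound on $d_X$ gives a bound on $d$. The group $\Pi$ acts geometrically on every fiber, and this identifies the boundary of every fiber with $\partial\Pi$.

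Given a direction $t$, put $Y_j=t^jY$. The map $gt^jo\mapsto gt^{j+1}o$, for $g\in\Pi$, extends to a quasi-isometry $Y_j\to Y_{j+1}$ with uniform constants. It moves points a bounded distance in $X$ and induces the identity on $\partial\Pi$. A \emph{$\kappa$-section} over an interval of integers is a sequence $y_j\in Y_j$ with $d_X(y_j,y_{j+1})\leq\kappa$. It is a quasigeodesic of $X$, with constants depending only on $\kappa$.

\smallskip
\noindent{\bf Traces.} A \emph{line} is a pair of distinct points of $\partial\Pi$. Its \emph{trace} in a fiber is the geodesic joining these points. In the surface case, the \emph{trace} of a cut is the trace of its pair of endpoints. In the free case, the trace of $\ell$ in a fiber is $U^+\cap U^-$, where $U^\pm$ is the closed $\frac12$-neighborhood of the convex hull of $\partial^\pm\ell$ in that fiber. In its own fiber, a cut is its own trace. Traces are a form of Mitra's ladders \cite{Mit98} and, for trees, of the slices of Guirardel's core \cite{Gui05}.

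\begin{lemma}[Traces]\label{traces}
The trace of a cut $\ell$ in any fiber is nonempty, closed, convex and $Z_\ell$-cocompact. Each component of its complement has a sign, shared by all ideal points of that component outside $\partial Z_\ell$.

Moreover, there is a constant $\kappa$ such that the following holds in every direction. Through each point of a trace of a cut or line $\mu$ in some $Y_j$ there is a $\kappa$-section over $\Z$ lying in the traces of $\mu$. Its projections to the traces of any line also form a $\kappa$-section.
\end{lemma}

\begin{proof}
The first paragraph is clear for surfaces. In the tree, every vertex has two branches containing ends of the same sign, so it lies in one of the two convex hulls. Hence $U^+$ and $U^-$ cover the tree, and therefore meet. Their intersection is bounded because $\partial^+\ell$ and $\partial^-\ell$ are disjoint and compact. If a complementary component had ends of both signs, its initial segment would lie in both $U^+$ and $U^-$, which is absurd.

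By the Morse lemma, the quasi-isometries between adjacent fibers preserve lines and convex hulls up to a uniform error. In a tree, a point within $r$ of two intersecting convex sets is within $r$ of their intersection. So all traces are preserved up to a uniform error, and we can build the section one step at a time. The last assertion holds, after enlarging $\kappa$, because these quasi-isometries commute with projection to a line up to a uniform error.
\end{proof}

From now on \emph{section} means $\kappa$-section.

\smallskip
\noindent{\bf Attracting sets.} For a direction $t$, let $V_t\subset\partial X$ be the set of endpoints of sections over $[0,\infty)$ in that direction. It is $\Pi$-invariant. A point of $\partial\Pi$ is \emph{periodic} if it is fixed by a nontrivial element of $\Pi$. A line is \emph{periodic} if both of its endpoints are.

\begin{lemma}[Disjoint attracting sets]\label{disjoint}
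The sets $V_t$ are pairwise disjoint. A ray in a fiber with periodic endpoint is a quasigeodesic of $X$. The map $q$ is injective on periodic points and sends none of them into any $V_t$. In particular, each trace of a periodic line is a quasigeodesic of $X$.
\end{lemma}

\begin{proof}
The statement on rays holds because infinite cyclic subgroups of $E$ are undistorted. Quasigeodesic rays of $X$ with the same endpoint are at finite Hausdorff distance. By projecting to the tree of $Q$, we see that this is impossible for sections in different directions, and for a section and a ray in a fiber. For two rays in one fiber it forces finite Hausdorff distance in that fiber.
\end{proof}

\subsection{Flaring and blocking cuts}
Fix a direction $t$. Given $N$, let $h$ be $\lfloor N/2\rfloor$ or $\lceil N/2\rceil$. We call $Y_h$ the \emph{middle fiber}, and write $\bar\mu$ for the trace of $\mu$ in it.

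\begin{lemma}[Flaring along periodic lines]\label{flare}
There is a constant $M$ with the following property. Let $\lambda$ be a periodic line, let $r>0$, and let $N$ be sufficiently large in terms of $\lambda$ and $r$. If $y,z$ are sections over $[0,N]$ lying in the traces of $\lambda$, and $d(y_N,z_N)\leq r$, then $d(y_h,z_h)\leq M$.
\end{lemma}

\begin{proof}
Consider the quadrilateral in $X$ formed by $y$, $z$ and the geodesics $[y_0,z_0]$ and $[y_N,z_N]$. It is $\delta'$-thin, where $\delta'$ depends only on $X$ and $\kappa$. By Lemma \ref{disjoint}, the side $[y_0,z_0]$ stays within a distance of $Y_0$ which depends only on $\lambda$. The side $[y_N,z_N]$ stays within $r$ of $Y_N$. So, for large $N$, the point $y_h$ is within $\delta'$ of some $z_j$. Then $|j-h|\leq\delta'$, and $d_X(y_h,z_h)\leq(1+\kappa)\delta'$. This bounds $d(y_h,z_h)$ independently of $\lambda$ and $r$.
\end{proof}

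\begin{lemma}[Many blocking cuts]\label{supply}
Let $\lambda$ be a periodic line, let $n\geq1$, and let $N$ be sufficiently large in terms of $\lambda$ and $n$. For every $w\in\bar\lambda$ there are $n$ distinct cuts $b$ of $Y_N$ such that the endpoints of $\lambda$ have opposite signs for $b$, and the projection of $\bar b$ to $\bar\lambda$ lies within $M$ of $w$.
\end{lemma}

\begin{proof}
Take a section $z$ in the traces of $\lambda$ with $z_h=w$. There are $n$ distinct cuts of $Y_N$ which cross the trace of $\lambda$ and project to it within some distance $r=r(n)$ of $z_N$. For trees this is clear. For surfaces, filling and compactness show that every geodesic segment of a certain fixed length crosses a cut at an angle bounded away from zero.

Let $b$ be one of these cuts and let $x\in\bar b$. Take the section through $x$ in the traces of $b$ given by Lemma \ref{traces}, and project it to the traces of $\lambda$. The resulting section $y$ satisfies $d(y_N,z_N)\leq r$. By Lemma \ref{flare}, the projection $y_h$ of $x$ is within $M$ of $w$.
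\end{proof}

\subsection{Families of disjoint cuts}\label{sec:families}
For every cut $m$ and each sign, choose a $Z_m$-orbit of periodic points of that sign. Do this $E$-equivariantly, and call the chosen points the \emph{marked points} of $m$.

Let $A\geq1$. For every cut $\ell$ choose, $E$-equivariantly, a $Z_\ell$-invariant set $\Xi_\ell\subset\partial\Pi\smallsetminus\partial Z_\ell$ of periodic points, finite modulo $Z_\ell$, with the following two properties.
\begin{enumerate}
\item[(a)] For every $\xi'\in\partial\Pi\smallsetminus\partial Z_\ell$ there exists $\xi\in\Xi_\ell$ such that $\langle\xi,\xi'\rangle_\ell\geq A$ in the fiber of $\ell$.
\item[(b)] If $m$ is a cut in the fiber of $\ell$ and $d(\ell,m)\leq A$, then $\Xi_\ell$ contains a marked point of $m$ of each sign.
\end{enumerate}
This is possible because periodic points are dense, $Z_\ell$ acts cocompactly on $\partial\Pi\smallsetminus\partial Z_\ell$, and the cuts in (b) fall into finitely many $Z_\ell$-orbits. For each $\xi\in\Xi_\ell$ choose also, equivariantly, a periodic line $\lambda_\xi$ joining $\xi$ to a point of the opposite sign for $\ell$. None of these choices depends on $N$.

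\begin{proposition}[Families]\label{families}
For every $A\geq1$ there exist $D=D(A)\geq A$ and $N(A)\geq D^2$ with the following property. For every direction and every $N\geq N(A)$, there are a number $s$ with $1\leq s\leq D/100$, and a $\Pi$-invariant partition of the cuts of $Y_0\cup Y_N$ into \emph{families}, such that:
\begin{enumerate}
\item Each family is invariant under a finite index subgroup of $\Pi$. Distinct cuts $\ell,m$ of a family satisfy $d(\bar\ell,\bar m)\geq s/2$.
\item For every $\ell$ and every $\xi\in\Xi_\ell$, the family of $\ell$ contains a cut $b\neq\ell$ with $d(\bar\ell,\bar b)\leq2s$, for which every $\xi'$ with $\langle\xi,\xi'\rangle_{\bar\ell}>100s$ has sign opposite to that of $\bar\ell$.
\item If $\ell,m$ lie in the same fiber and $d(\ell,m)\leq A$, then $d(\bar\ell,\bar m)\notin[s/2,2s]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the middle fiber. The letter $c$ denotes constants depending only on $Y$ and $M$, and $s_0$ is a constant much larger than all of them. Let $\calT$ be a set of representatives for the $\Pi$-orbits of cuts of $Y_0\cup Y_N$. The numbers $|\calT|$ and $\sum_{\tau\in\calT}|\Xi_\tau/Z_\tau|$ do not depend on $N$. Since $E$ is hyperbolic, $t$ has no nontrivial periodic conjugacy class in $\Pi$. So the translation lengths in $Y_h$ of the nontrivial elements of each $Z_\tau$ tend to infinity with $N$.

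\smallskip
\emph{Step 1: the scale.} Let $\xi,\xi'\in\Xi_\tau$. By (H2), for large $N$ there is at most one $z\in Z_\tau$ with $\langle\xi,z\xi'\rangle_{\bar\tau}>c$. List all of these overlaps, together with the distances $d(\bar\ell,\bar m)$ for the pairs in (3). The length of the list is bounded by a number $a$ independent of $N$. So for one of the numbers $s=10^{5i}s_0$, with $0\leq i\leq a$, the interval $[s/100,100s]$ contains no entry. This gives (3). Put $D=\max\{A,10^{5a+2}s_0\}$, and take $N$ so large that the translation lengths above exceed $D$.

Call $\xi,\xi'\in\Xi_\tau$ equivalent if $\langle\xi,\xi'\rangle_{\bar\tau}>100s$. By (H1) and the choice of $s$, this is an equivalence relation, and $Z_\tau$ acts freely on the classes. Let $\Xi'_\tau$ be a $Z_\tau$-invariant set of representatives. Distinct points of $\Xi'_\tau$ have overlap less than $s/100$.

\smallskip
\emph{Step 2: the blocking cuts.} We treat in turn each $\tau\in\calT$ and each representative $\xi$ of a $Z_\tau$-orbit in $\Xi'_\tau$. The geodesic $\bar\lambda_\xi$ meets $\bar\tau$. Let $w_\xi$ be its point at distance $s$ from $\bar\tau$ on the side of $\xi$. Lemma \ref{supply}, applied to $\lambda_\xi$ and $w_\xi$, gives $n$ candidate cuts at the end of the interval $[0,N]$ opposite to $\tau$. (If $\tau\subset Y_N$, translate by $t^{-N}$ and use the direction $t^{-1}$.)

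Write a candidate as $g\sigma$ with $g\in\Pi$ and $\sigma\in\calT$, and call $g^{-1}w_\xi$ its \emph{foot} on $\sigma$. The foot is defined up to $Z_\sigma$. We want it to be at distance at least $s$ from the projections of $\Xi_\sigma$ to $\bar\sigma$, and from the $Z_\sigma$-orbits of the feet chosen earlier on $\sigma$. The number of $Z_\sigma$-orbits to be avoided is bounded independently of $N$. So is the number of elements of $\Pi$ which take one given point to within $D$ of another, because the actions of $\Pi$ on the fibers differ only by automorphisms of $\Pi$. Hence the number of unsuitable candidates is bounded in terms of $A$. Take $n$ larger than this bound, and take $N$ large enough for Lemma \ref{supply}. Let $b_\xi$ be a suitable candidate, and put $b_{z\xi}=zb_\xi$ for $z\in Z_\tau$.

The trace $\bar b_\xi$ meets $\bar\lambda_\xi$, and it projects to $\bar\lambda_\xi$ within $M$ of $w_\xi$. The trace $\bar\tau$ also meets $\bar\lambda_\xi$, so its projection to $\bar\lambda_\xi$ lies within $c$ of $\bar\tau$. By (H2), every geodesic from $\bar\tau$ to $\bar b_\xi$ passes within $c$ of $w_\xi$. We obtain:
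\begin{enumerate}
\item[(i)] $s-c\leq d(\bar\tau,\bar b_\xi)\leq s+M$, and $\bar\tau$ projects to $\bar b_\xi$ within $c$ of $w_\xi$.
\item[(ii)] $\langle x,\xi\rangle_{\bar\tau}\geq s-c$ for every $x\in\bar b_\xi$.
\item[(iii)] Every ray to $\xi$ which starts within distance $1$ of $\bar b_\xi$ passes within $c$ of $w_\xi$.
\end{enumerate}
Here (ii) follows from (H1), using a point of $\bar b_\xi\cap\bar\lambda_\xi$ as the intermediate point, and (iii) follows from (H2).

Suppose that $\xi'\neq\xi$ and $\langle\xi,\xi'\rangle_{\bar\tau}>2s$. By (iii), the geodesic from $\xi'$ to $\xi$ stays at distance more than $1$ from $\bar b_\xi$. So $\xi$ and $\xi'$ have the same sign for $b_\xi$. The trace $\bar\tau$ has the opposite sign, since it is joined to the other endpoint of $\lambda_\xi$ by a ray missing $\bar b_\xi$. By (H1), the cut $b_\xi$ therefore has the properties in (2) for all points of $\Xi_\tau$ equivalent to $\xi$. It remains to put $\tau$ and $b_\xi$ in one family.

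\smallskip
\emph{Step 3: ping-pong.} Let $\calB$ be the $\Pi$-graph whose vertices are the cuts of $Y_0\cup Y_N$, with one free orbit of edges $(\tau,b_\xi)$ for each choice made in Step 2. There are two kinds of edges at $\tau\in\calT$. The \emph{outgoing} edges lead to the cuts $b_\xi$, for $\xi\in\Xi'_\tau$. By (ii) and (H2), $\bar b_\xi$ projects to $\bar\tau$ within $c$ of the projection of $\xi$. The \emph{incoming} edges correspond to the points in the $Z_\tau$-orbits of the feet on $\tau$. By (i), the trace of the other end of such an edge projects to $\bar\tau$ within $c$ of the corresponding point.

Consider two distinct edges at $\tau$, leading to $m$ and $m'$, and let $x\in\bar m$ and $x'\in\bar m'$. If one of the edges is incoming, then the projections of $x$ and $x'$ to $\bar\tau$ are at least $s-c$ apart. So $\langle x,x'\rangle_{\bar\tau}\leq c$ by (H2). If both are outgoing, then $\langle x,x'\rangle_{\bar\tau}\leq s/100+c$ by (ii), (H1) and Step 1.

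Thus Lemma \ref{chain}, with $B=s/100+c$, applies to the traces along any reduced path in $\calB$. It follows that the components of $\calB$ are trees, and that distinct cuts of one component have traces at least $s/2$ apart.

\smallskip
\emph{Step 4: separability.} Let $\calB_0$ be a component of $\calB$, and let $K<\Pi$ be its stabilizer. Two vertices of $\calB_0$ in the same $\Pi$-orbit are in the same $K$-orbit, and likewise for edges. So $K$ acts on $\calB_0$ with finite quotient and cyclic or trivial stabilizers. Hence $K$ is finitely generated.

Let $\tau_1,\ldots,\tau_r$ represent the $K$-orbits of vertices of $\calB_0$. The elements $g\in\Pi$ with $g\tau_i\neq\tau_j$ and $d(g\bar\tau_i,\bar\tau_j)<s/2$ form finitely many double cosets $Z_{\tau_j}gZ_{\tau_i}$. None of them meets $K$, by Step 3. Since $K$ is separable and contains every $Z_{\tau_i}$, some finite index subgroup $\Pi'\geq K$ misses all of these double cosets.

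Declare the union of the orbits $\Pi'\tau_i$ to be a family. It contains the vertices of $\calB_0$ and satisfies (1). Its $\Pi$-translates are equal or disjoint, because the $\tau_i$ lie in distinct $\Pi$-orbits and $Z_{\tau_i}<\Pi'$. Doing this once for each $\Pi$-orbit of components gives the required partition.
\end{proof}

The conclusions of Proposition \ref{families} are symmetric in the two ends $Y_0$ and $Y_N$. We will use this without further comment.

\subsection{Clusters}
Fix a family, and remove its traces from the middle fiber. Call two of the remaining regions equivalent if they have the same sign for every cut of the family. The traces are connected and disjoint. So the regions of a given sign which are adjacent to a given trace are all equivalent. We obtain a connected graph whose vertices are the equivalence classes and whose edges are the cuts. Every edge separates this graph, so it is a tree.

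An \emph{oriented cut} is a cut $m$ with one sign declared \emph{inner} and the other \emph{outer}. We write $\dout m$ for the set of ideal points of outer sign. A \emph{cluster} is the set of cuts incident to one vertex of the tree of a family, oriented so that the vertex is on the inner side. The set of all clusters is $\Pi$-invariant. Every oriented cut of $Y_0\cup Y_N$ belongs to exactly one cluster.

\begin{lemma}[Structure of clusters]\label{clusters}
Let $\fc$ be a cluster and let $C<\Pi$ be its stabilizer.
\begin{enumerate}
\item The sets $\dout m$, for $m\in\fc$, partition $\partial\Pi\smallsetminus\partial C$. Distinct cuts of $\fc$ in the same fiber have disjoint outer half-spaces in that fiber.
\item $C$ is finitely generated and has infinite index in $\Pi$. The union of the cuts of $\fc$ is $C$-cocompact and is quasiconvex in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R\subset Y_h$ be the union of the regions of the corresponding vertex and the traces of the cuts of $\fc$. Its complement is the disjoint union, over $m\in\fc$, of the outer components of $Y_h\smallsetminus\bar m$. So $R$ is closed and convex. As the vertex varies, the sets $R$ form a locally finite collection, invariant under a finite index subgroup of $\Pi$. Hence $C$ acts cocompactly on $R$. In particular, $C$ is finitely generated and $\partial C=\partial R$.

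A ray to a point outside $\partial R$ eventually stays in an outer component of exactly one cut of $\fc$. This gives the partition. Two open half-spaces of a fiber which meet have a common ideal point in the interiors of their boundaries, so (1) follows. Since $\partial C\neq\partial\Pi$, the index of $C$ is infinite.

Two oriented cuts of $\fc$ in the same $\Pi$-orbit are in the same $C$-orbit, and $Z_m<C$ for $m\in\fc$. This gives cocompactness. Quasiconvexity follows from Theorem \ref{cc}(2).
\end{proof}

\begin{lemma}[Dichotomy]\label{dichotomy}
Let $\ell\subset Y_0$ and $m$ be distinct cuts of a cluster, and let $\xi'\in\dout m$. Then at least one of the following holds:
\begin{enumerate}
\item $d(\bar\ell,\bar m)\leq D$.
\item There is a line $\mu$ with endpoint $\xi'$ such that $d(\bar\ell,\bar\mu)\leq D$, while the trace of $\mu$ in $Y_0$ is at distance at least $A$ from $\ell$.
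\end{enumerate}
Moreover, if $m\subset Y_0$ then $d(\ell,m)>A$.
\end{lemma}

\begin{proof}
We first prove the following claim: if $\langle\xi,\xi'\rangle_{\bar\ell}>100s$ for some $\xi\in\Xi_\ell$, then $d(\bar\ell,\bar m)\leq2s$.

Let $b$ be given by Proposition \ref{families}(2), and let $\beta$ be a segment of length at most $2s$ from $\bar\ell$ to $\bar b$. Suppose that $\bar m$ misses $\beta$, so that $m\neq b$. Let $U$ be the component of $Y_h\smallsetminus\bar b$ which has $\xi'$ as an ideal point. The traces $\bar\ell$ and $\bar m$ have the same sign for $b$, since $\ell$ and $m$ lie in one cluster. The component $U$ has the other sign. Hence the connected set $\bar\ell\cup\beta\cup\bar b\cup U$ misses $\bar m$. Then $\xi'$ has the same sign for $m$ as $\bar\ell$, namely the inner one. This contradiction proves the claim.

Now choose $\xi\in\Xi_\ell$ as in property (a). If $\langle\xi,\xi'\rangle_{\bar\ell}>100s$, the claim gives (1). Otherwise (2) holds for the line $\mu=\{\xi,\xi'\}$.

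Finally, suppose that $m\subset Y_0$ and $d(\ell,m)\leq A$. By (b), there is a point of $\dout m$ in $\Xi_\ell$. Apply the claim with $\xi=\xi'$ equal to this point. Together with Proposition \ref{families}(1), it gives $s/2\leq d(\bar\ell,\bar m)\leq2s$. This contradicts Proposition \ref{families}(3).
\end{proof}

Since $N\geq A$, it follows that the $d_X$-distance between distinct cuts of a cluster tends to infinity with $A$, uniformly in all other choices.

\subsection{Attraction}

\begin{proposition}[Clusters are attracted]\label{attraction}
Fix a cut $\ell\subset Y$ and a direction $t$. Let $A_n\to\infty$ and $N_n\geq N(A_n)$. Let $m_n\neq\ell$ lie in a cluster with $\ell$, constructed with these parameters. Then there are $z_n\in Z_\ell$ such that, along a subsequence, the sets $z_nm_n$ converge in $X\cup\partial X$ to a point of $V_t$.
\end{proposition}

\begin{proof}
Let $\xi'_n$ be an outer marked point of $m_n$, and apply Lemma \ref{dichotomy}. After passing to a subsequence, the same alternative holds for all $n$. Let $\mu_n$ be the cut $m_n$ in case (1), and the given line in case (2). Put $e=N_n$ if $\mu_n$ is a cut of $Y_{N_n}$, and put $e=0$ otherwise. We omit the index $n$ from $e$, $h$ and the sections.

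By Lemma \ref{traces}, there are sections $p$ in the traces of $\ell$ and $y$ in the traces of $\mu_n$ with $d(p_h,y_h)\leq D(A_n)$. Translating by an element $z_n\in Z_\ell$, we may assume that $p_0$ stays in a bounded set. Along a subsequence, the sections $p$ converge to a section over $[0,\infty)$. The points $p_h$ converge to its endpoint $\zeta\in V_t$.

We claim that $y_e\to\zeta$. Since $N_n\geq D(A_n)^2$, the distance from $p_0$ to the geodesic $[p_h,y_h]$ of $X$ tends to infinity. So does the distance from $p_0$ to the part of $y$ between $y_h$ and $y_e$. This is clear if $e=N_n$. If $e=0$, then $d(p_0,y_0)\geq A_n$ by Lemma \ref{dichotomy}, and
\[d_X(p_0,y_j)\geq\max\{\,j,\ d_X(p_0,y_0)-\kappa j\,\}.\]
Thus $p_h$ is joined to $y_e$ by two uniform quasigeodesics which leave every bounded set. This proves the claim.

Let $\hat m_n$ be the union of $m_n$ with the ray, in the fiber of $m_n$, from the projection of $\xi'_n$ on $m_n$ to $\xi'_n$. There are finitely many $E$-orbits of such sets, so they are uniformly quasiconvex in $X$ by Lemma \ref{disjoint}. Their distance from $p_0$ tends to infinity. This is clear when $m_n\subset Y_{N_n}$. When $m_n\subset Y_0$, the cut $\ell$ lies on the inner side of $m_n$ by Lemma \ref{clusters}(1), and so $d(\ell,\hat m_n)>A_n$. It therefore suffices to find one point or ideal point of each $\hat m_n$ such that these converge to $\zeta$.

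In case (1), take $y_e\in m_n$. In case (2), the point $y_0$ lies on a geodesic of $Y$ which ends at $\xi'_n$ and is at distance at least $A_n$ from $p_0$. So, along a subsequence, $y_0$ and $\xi'_n$ converge to the same point of $\partial\Pi$. By Theorem \ref{cc}(3), $q(\xi'_n)\to\zeta$. Since $q(\xi'_n)$ is an ideal point of $\hat m_n$, the proof is complete.
\end{proof}

\section{Virtually special extensions from clusters}\label{special}

Given $A$ and exponents $n_i\geq N(A)$, let
\[G=\langle\Pi,t_1^{n_1},\ldots,t_k^{n_k}\rangle<E.\]
This group is hyperbolic by Theorem \ref{cc}(1). The fibers $gY$, for $g\in G$, are the vertices of a tree $T$ whose edges are the pairs $(gY,gt_i^{n_i}Y)$. Construct clusters over each edge $(Y,t_i^{n_i}Y)$ as in Section \ref{single}, and translate them by $G$. Then every oriented cut over a vertex of $T$ belongs to exactly one cluster over each of the $2k$ incident edges.

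Independently of $A$ and the $n_i$, fix a cut $\ell_*\subset Y$ and a periodic line whose endpoints have opposite signs for $\ell_*$. Let $\lambda_*\subset Y$ be the trace of this line.

\subsection{Turning between directions}

\begin{lemma}[Turning]\label{turning}
There exist $A_0$ and $B$ such that the following hold whenever $A\geq A_0$ and $n_i\geq N(A)$.
\begin{enumerate}
\item Let $m,m'\neq\ell$ lie in clusters with $\ell$ over two different edges of $T$. Then every geodesic of $X$ from $m$ to $m'$ passes within $B$ of $\ell$.
\item Let $m\neq\ell_*$ lie in a cluster with $\ell_*$. Then every geodesic of $X$ from $m$ to $\lambda_*$ passes within $B$ of $\ell_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) fails. There are finitely many orbits of cuts, so we may fix $\ell\subset Y$ and the two directions $t\neq t'$. We obtain parameters $A_n\to\infty$, and points $x_n\in m_n$ and $x'_n\in m'_n$, with $d_X(\ell,[x_n,x'_n])\to\infty$. By Proposition \ref{attraction}, we may assume that
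\[z_nx_n\to\zeta\in V_t\qquad\text{and}\qquad z'_nx'_n\to\zeta'\in V_{t'},\]
where $z_n,z'_n\in Z_\ell$.

If $z_n(z'_n)^{-1}$ is constant along a subsequence, then $z_nx'_n$ converges to a $Z_\ell$-translate of $\zeta'$. Otherwise $z_n(z'_n)^{-1}$ tends to infinity in the cyclic group $Z_\ell$. Since $\zeta'\notin q(\partial Z_\ell)$, north--south dynamics shows that a subsequence of $z_nx'_n$ converges to a point of $q(\partial Z_\ell)$. In both cases the limit differs from $\zeta$, by Lemma \ref{disjoint}. So the geodesics $z_n[x_n,x'_n]$ meet a fixed ball. This is a contradiction, because $z_n\ell=\ell$.

For (2), use the same argument with $x'_n\in\lambda_*$ and $z'_n=1$. Now $\zeta'$ is an endpoint of $\lambda_*$ in $\partial X$. By Lemma \ref{disjoint}, it is not in $q(\partial Z_{\ell_*})$ and its translates are not in $V_t$.
\end{proof}

Put $\Delta=10B+c_\delta$, where $\delta$ is a hyperbolicity constant of $X$. Fix $A\geq A_0$ so large that distinct cuts of a cluster are at $d_X$-distance at least $4\Delta$. For the rest of this section, fix any exponents $n_i\geq N(A)$.

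\subsection{A quasiconvex wall}
Consider the equivalence relation, on oriented cuts over the vertices of $T$, which is generated by membership in a common cluster. Give $\ell_*$ an orientation and let $\calW$ be its class. Let $|\calW|\subset X$ be the union of the cuts of $\calW$, and let $L<G$ be the stabilizer of $\calW$.

Two members of $\calW$ in the same $G$-orbit are in the same $L$-orbit, and $L$ contains the stabilizer of each member. So $L$ acts cocompactly on $|\calW|$.

\begin{proposition}[Quasiconvexity]\label{qc}
The subgroup $L$ is quasiconvex in $G$. No cut occurs in $\calW$ with both orientations. The geodesic $\lambda_*$ meets no cut of $\calW$ other than $\ell_*$, and the distance to $|\calW|$ tends to infinity along both of its ends.
\end{proposition}

\begin{proof}
Join two distinct members of $\calW$ by a shortest sequence $\ell_0,\ldots,\ell_n$ of oriented cuts in which consecutive terms share a cluster. Consecutive clusters are distinct and contain a common oriented cut. So they lie over different edges of $T$. By Lemma \ref{turning}(1), Lemma \ref{chain} applies to this sequence. In particular $d_X(\ell_0,\ell_n)\geq2\Delta$, which proves the statement on orientations.

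The same lemma shows that a geodesic from $\ell_0$ to $\ell_n$ stays uniformly close to a union of geodesics, each of which has both endpoints on the cuts of one cluster in $\calW$. There are finitely many $G$-orbits of clusters, and each cluster is quasiconvex by Lemma \ref{clusters}(2). So $|\calW|$ is quasiconvex in $X$. Hence $L$ is finitely generated and undistorted in $E$. It is then undistorted in $G$, and so quasiconvex in $G$.

Now take $\ell_0=\ell_*$ and $x\in\lambda_*$. If $d_X(x,\ell_*)\leq\Delta$, then $d_X(x,\ell_n)\geq\Delta$. Otherwise, by Lemma \ref{turning}(2), Lemma \ref{chain} applies to $\{x\},\ell_0,\ldots,\ell_n$. It gives $d_X(x,\ell_n)\geq\frac12d_X(x,\ell_*)$. Since $d_X(x,\ell_*)$ tends to infinity along both ends of $\lambda_*$, the last statement follows.
\end{proof}

\begin{proposition}[Separation]\label{codim}
A subgroup of index at most two in $L$ has codimension one in $G$.
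\end{proposition}

\begin{proof}
We construct $u\colon G\to\Z/2$. On each coset of $\Pi$ we require that $u(g)+u(g')$ be the number, modulo $2$, of cuts of $\calW$ which separate $go$ from $g'o$ in their fiber. This determines $u$ on each coset up to a constant.

To compare adjacent cosets, consider an edge of $T$. To simplify notation, translate it to $(Y,t^NY)$, where $t=t_i$ and $N=n_i$. Let $\fc$ be a cluster over this edge, with stabilizer $C$. For $g\in\Pi$, count the cuts $m\in\fc$ whose outer half-space contains $go$ (if $m\subset Y$) or $gt^No$ (if $m\subset t^NY$). By Lemma \ref{clusters}(1), there are at most two. Let $f_\fc(g)\in\Z/2$ be one plus this number.

We claim that $f_\fc$ vanishes outside finitely many cosets $Cg$. If not, choose shortest elements $g_n$ in infinitely many cosets on which $f_\fc\neq0$. Since $C$ is quasiconvex in $\Pi$, a subsequence converges to a point $\xi\in\partial\Pi\smallsetminus\partial C$. By Lemma \ref{clusters}(1), $\xi\in\dout m$ for exactly one $m\in\fc$. This cut is counted for all large $n$. The outer half-spaces of the other cuts lie in a bounded neighborhood of the convex hull of the closed set $\partial\Pi\smallsetminus\dout m$, in the appropriate fiber. That neighborhood does not accumulate at $\xi$. So $f_\fc(g_n)=0$ for large $n$, a contradiction.

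By the claim, the supports of the functions $f_\fc$ form a locally finite collection. Consider the function
\[g\longmapsto u(g)+u(gt^N)+\sum_{\fc}f_\fc(g),\qquad g\in\Pi,\]
where $\fc$ ranges over the clusters in $\calW$ over our edge. Each cut of $\calW$ in either fiber belongs to exactly one of these clusters. So each cut contributes twice or not at all to the difference of two values, and the function is constant. Since $T$ is a tree, we can choose the constants on the cosets so that this function is zero for every edge.

This determines $u$ up to one global constant. Hence a subgroup $L_0$ of index at most two in $L$ preserves $u$. Take the Cayley graph of $G$ for a finite generating set of $\Pi$ together with the $t_i^{n_i}$. If $u$ changes along an edge of this graph, then that edge either crosses a cut of $\calW$ or lies over the support of some $f_\fc$ with $\fc\subset\calW$. There are finitely many $L_0$-orbits of such edges.

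Finally, by Proposition \ref{qc}, $u$ takes different values at orbit points near the two ends of $\lambda_*$. These points are arbitrarily far from $L_0$ in $E$, and so also in $G$.
\end{proof}

\subsection{One wall suffices}

\begin{lemma}\label{small}
Every quasiconvex subgroup $P$ of infinite index in $G$ is virtually special.
\end{lemma}

\begin{proof}
The subgroup $P\cap\Pi$ has infinite index in $\Pi$. Otherwise $P$ would have the same limit set as the normal subgroup $\Pi$, namely $\partial G$, and $P$ would have finite index.

The group $P$ is hyperbolic, hence finitely presented, and we split it by the method of Bieri--Strebel \cite{BS78}. Lift a basis of the free group $P/(P\cap\Pi)$ to elements $s_1,\ldots,s_r$. Complete them to a generating set of $P$ by a finite set $S\subset P\cap\Pi$. Each of the finitely many relators is freely equal to a product of words $wa^{\pm1}w^{-1}$, where $a\in S$ and $w$ lies in a fixed ball $W$ of the free group $\langle s_1,\ldots,s_r\rangle$. Put
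\[J=\langle waw^{-1}: a\in S,\ w\in W\rangle,\qquad J_i=\langle waw^{-1}: a\in S,\ w\in W,\ s_iw\in W\rangle.\]
Form the multiple HNN extension of $J$ in which $s_i$ conjugates $J_i$ into $J$ as it does in $P$. It is generated by $S$ and the $s_i$, it maps onto $P$, and it satisfies the relators of $P$. So it is isomorphic to $P$.

The groups $J$ and $J_i$ are finitely generated and of infinite index in $\Pi$. So they are free, and by Theorem \ref{cc}(2) they are undistorted in $E$, hence in $P$. Now apply Theorem \ref{cubes}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $N=N(A)$. By Propositions \ref{qc} and \ref{codim}, the group $G$ has a quasiconvex subgroup of codimension one. Consider the action given by Theorem \ref{cubes}(1). Its cell stabilizers are quasiconvex by Theorem \ref{cubes}(2), and they have infinite index because orbits are unbounded. They are virtually special by Lemma \ref{small}. So $G$ is virtually special, by Theorem \ref{cubes}(2).
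\end{proof}

Combining this with Theorems \ref{cc} and \ref{cubes}(4) gives the following.

\begin{corollary}\label{linear}
Let $\phi_1,\ldots,\phi_k$ be independent pseudo-Anosov classes of a closed orientable surface of genus $\geq2$, or independent atoroidal fully irreducible outer automorphisms of a free group. For some $n\geq1$, the extension of $\Pi$ by $\langle\phi_1^n,\ldots,\phi_k^n\rangle\cong F_k$ is hyperbolic, virtually special and linear over $\Z$.
\end{corollary}

\section{From virtually special extensions to incoherence}\label{incoherence}

We now allow arbitrary monodromy. The following definition adapts the excessive homology of \cite{KW22}.

\begin{definition}
An extension $1\to\Pi\to H\to Q\to1$ is \emph{excessive} if there is a subgroup $H'<H$ such that $\Pi'=H'\cap\Pi$ has finite index in $\Pi$, the quotient $H'/\Pi'$ is nonabelian free, and some homomorphism $\chi\colon H'\to\Z$ is nonzero on $\Pi'$.
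\end{definition}

To show that an extension is excessive, we may replace $Q$ by a nonabelian free subgroup. The extension then splits, so we may also replace $\Pi$ by a characteristic subgroup of finite index. For a split extension, an invariant homomorphism $\Pi\to\Z$ extends to $H$. Finally, we may divide by a normal subgroup of $H$ contained in $\Pi$, because $H'$ and $\chi$ can be pulled back.

\begin{proposition}\label{excessive}
Let $\Pi$ be a nontrivial finitely generated free group or a closed hyperbolic surface group. If $Q$ contains a nonabelian free group, then every extension of $\Pi$ by $Q$ is excessive.
\end{proposition}

\begin{proof}
We may assume that $Q$ is free of rank two. If the monodromy $Q\to\Out(\Pi)$ is not injective, its kernel contains $F_2$. The extension over this $F_2$ is $\Pi\times F_2$, and we are done. In particular this covers $\Pi=\Z$. So in each case below we may regard $Q$ as a subgroup of $\Out(\Pi)$, and then $H=E_Q$.

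Suppose that $Q$ contains two elements as in Corollary \ref{linear}. Let $G<H$ be the resulting virtually special extension, and let $1\neq a\in\Pi$. By Theorem \ref{cubes}(4), a finite index subgroup of $G$ retracts onto a nontrivial subgroup of $\langle a\rangle$. So the extension is excessive. We now deal with the remaining cases.

\smallskip
\emph{Surface groups.} We may assume that the surface is orientable and that $Q$ preserves orientation. The group $Q$ is not virtually cyclic. By \cite{Iva92}, it either contains two independent pseudo-Anosov classes, or virtually fixes an essential simple closed curve $\gamma$. The first case has been treated.

In the second case, pass to the mod $2$ homology cover, with group $\Pi'$. The components of the preimage of $\gamma$ are nonseparating. A lift of the stabilizer of $\gamma$ in $Q$ permutes their homology classes up to sign. So a finite index subgroup of this lift fixes a nonzero class in $H_1(\Pi';\Z)$. Intersection with that class is an invariant nonzero homomorphism $\Pi'\to\Z$.

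\smallskip
\emph{Free groups.} We use induction on the rank. Suppose that a finite index subgroup of $Q$ preserves the conjugacy class of a proper nontrivial free factor. Dividing $\Pi$ by the normal closure of that factor gives a nontrivial free group of smaller rank, and the induction hypothesis applies.

Otherwise $Q$ contains a fully irreducible element, by Handel--Mosher \cite{HM20}; see also \cite{Hor16}. By Uyanik \cite{Uya15}, either $Q$ contains an atoroidal fully irreducible element $\phi$, or $Q$ lies in the extended mapping class group of a compact surface with one boundary component and fundamental group $\Pi$. In rank two the second alternative always holds.

In the first case, the elements of $\Out(\Pi)$ which conjugate a nontrivial power of $\phi$ to a power of $\phi$ form a virtually cyclic group \cite{BFH97}. So some $Q$-conjugate of $\phi$ is independent of $\phi$, and this case has been treated.

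In the second case, let $b\in\Pi$ represent the boundary. The normal closure of $b^2$ in $\Pi$ is normal in $H$. The quotient of $\Pi$ by it is the group of a closed $2$-orbifold of Euler characteristic $\frac32-\operatorname{rank}\Pi<0$. This group has a characteristic closed hyperbolic surface subgroup of finite index. The result follows from the surface case.
\end{proof}

The final step is the argument of Kropholler--Walsh \cite{KW22}, which we include for completeness.

\begin{proof}[Proof of Theorem \ref{main1}]
Take $H'$, $\Pi'$ and $\chi$ from Proposition \ref{excessive}. We may assume that $H'/\Pi'$ has rank two. Then
\[H'=M_1*_{\Pi'}M_2,\qquad M_i=\Pi'\rtimes\Z.\]
The projection $\psi_i\colon M_i\to\Z$ has finitely generated kernel. By Bieri--Neumann--Strebel \cite{BNS87}, this is an open condition on rational characters. So, for a large integer $r$, the groups $K_i=\ker(\chi+r\psi_i)<M_i$ are finitely generated.

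Both $K_1$ and $K_2$ meet $\Pi'$ in $C=\ker(\chi|_{\Pi'})$. This is a nontrivial normal subgroup of infinite index in $\Pi'$, so it is free of infinite rank. By the normal form theorem for amalgams, the finitely generated group $K=\langle K_1,K_2\rangle$ is $K_1*_CK_2$. In the Mayer--Vietoris sequence
\[H_2(K;\mathbb Q)\to H_1(C;\mathbb Q)\to H_1(K_1;\mathbb Q)\oplus H_1(K_2;\mathbb Q),\]
the middle term is infinite dimensional and the last term is finite dimensional. Hence $H_2(K;\mathbb Q)$ is infinite dimensional, and $K$ is not finitely presented.
\end{proof}

\end{document}
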